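\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\PROOF}{\noindent{\em Proof}\,: }
\newcommand{\QED}{\hfill$\diamond$\vspace{5mm}}

\begin{document}
\title{Counting Reeb chords and topological entropy:\\ Ma\~n\'e's formula without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma\subset T^*M$ be a smooth fibrewise starshaped hypersurface over a closed manifold. Write $n_T(x,y)$ for the number of Reeb chords of length at most $T$ from the fibre over $x$ to the fibre over $y$. For Riemannian geodesic flows, Ma\~n\'e proved that
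\[\lim_{T\to\infty}\frac1T\log^+\int_{M\times M}n_T(x,y)\,dxdy=h_{top}.\]

We prove this formula for every $\Sigma$, in every dimension. In fact, for $0<\ep<h_{top}$ and large $T$, the pairs joined by at least $e^{(h_{top}-\ep)T}$ chords form a set of measure at least $e^{-\ep T}$. The same holds for every compactly supported Hamiltonian diffeomorphism of $T^*M$, with no twist condition. The formula can fail after a time change of the Reeb flow.
\end{abstract}

\section{\em Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n$ with an auxiliary Riemannian metric, and all objects are $C^\infty$. Let $\pi:T^*M\to M$ be the projection and $\lambda=\xi\,dx$ the Liouville form. A hypersurface $\Sigma\subset T^*M$ is {\em fibrewise starshaped} if $\Sigma=F^{-1}(1)$, where $F$ is positive and smooth off the zero section and positively homogeneous of degree one on the fibres. The Hamiltonian flow $\phi_t$ of $F$ on $\Sigma$ is the Reeb flow of $\lambda|_\Sigma$, and every Reeb flow on the spherization of $T^*M$ arises in this way. We write $h_{top}$ for its topological entropy. Riemannian and Finsler geodesic flows are the cases in which the fibres $\Sigma_x$ are centred ellipsoids or are strongly convex.

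For $x,y\in M$ and $T>0$, put
\[n_T(x,y)=\#\{(z,t)\in\Sigma_x\times(0,T]:\ \pi\phi_t(z)=y\},\]
and let $\log^+=\max(\log,0)$. For a Riemannian geodesic flow, Ma\~n\'e's formula \cite{M} reads
\begin{equation}
\lim_{T\to\infty}\frac1T\log^+\int_{M\times M}n_T(x,y)\,dxdy=h_{top}.\label{mane}
\end{equation}
The upper bound for the integral comes from Yomdin's theorem \cite{Y,PP} and has nothing to do with convexity. The lower bound uses the twist property of the vertical distribution, which comes from the convexity of the fibres. The later versions due to Niche \cite{N1,N2} concern optical Hamiltonians and magnetic flows, which also twist the vertical.

Much work has gone into deciding which theorems on geodesic flows remain true for Reeb flows on spherizations; see \cite{MS,FLS} and the appendices of \cite{AASS}. Macarini and Schlenk \cite{MS} bound $n_T(x,y)$ from below, for every $\Sigma$, by the homology of the loop space of $M$. This bound is topological, and it gives no exponential growth when $M$ is a sphere or a torus, however large $h_{top}$ may be. Lower bounds of dynamical origin have relied on hyperbolic sets. \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} bound the growth of Floer barcodes from below by the entropy of such sets. For flows on three-manifolds, Meiwes \cite{Me} approximates $h_{top}$ by the growth of chords between two curves adapted to a horseshoe. To our knowledge the following question has remained open, even when $M$ is a surface.
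\bigskip

\noindent{\bf Question I.} {\em Does (\ref{mane}) hold for every fibrewise starshaped hypersurface?}
\bigskip

There is a version for maps. Let $\Phi$ be the time one map of a compactly supported, time dependent Hamiltonian on $T^*M$. Let $h_{top}(\Phi)$ be its entropy on a disc bundle containing the support, and put
\[N_k(x,y)=\#\{z\in T_x^*M:\ \pi\Phi^k(z)=y\}.\]

\noindent{\bf Question I$'$.} {\em Does every such $\Phi$ satisfy
\begin{equation}
\lim_{k\to\infty}\frac1k\log^+\int_{M\times M}N_k(x,y)\,dxdy=h_{top}(\Phi)\,?\label{manemap}
\end{equation}}

The average in (\ref{mane}) cannot be replaced by the value at almost every pair: Burns and Paternain \cite{BP} found metrics on $S^2$ for which $n_T(x,y)$ grows at a rate below $h_{top}$ on a set of positive measure. Formula (\ref{mane}) by itself even allows the integral to be carried by an exponentially small set of pairs.
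\bigskip

\noindent{\bf Question II.} {\em How large is the set of pairs for which $\frac1T\log n_T(x,y)$ is close to $h_{top}$?}
\bigskip

We answer Questions I and I$'$ affirmatively. Both answers come from an estimate that addresses Question II: if $0<\ep<h_{top}$, then for all large $T$
\begin{equation}
\Vol\{(x,y):\ n_T(x,y)\ge e^{(h_{top}-\ep)T}\}\ \ge\ e^{-\ep T}.\label{large}
\end{equation}
This estimate appears to be new even for geodesic flows. The precise statements are Theorems \ref{maps} and \ref{flows}. They assume no convexity, hyperbolicity or genericity.

The paper is arranged as follows. Section 2 contains the upper bounds and reduces flows to maps. Section 3 gives examples. One of them shows that (\ref{mane}) is false for time changes of Reeb flows. It also shows the main difficulty: a measure of maximal entropy can be supported in an invariant open set which, for almost every $(x,y)$, contains no chord from $x$ to $y$. So the chords cannot in general be found by shadowing typical orbits, and we find them by Morse theory.

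In Section 4 we describe orbits of $\Phi$ as critical points of a function on a finite dimensional manifold, in the manner of Chaperon \cite{Ch} and Laudenbach and Sikorav \cite{LS}. Section 5 contains the main estimate. We first choose a quadratic boundary term for which the function has nearly $e^{kh_{top}(\Phi)}$ disjoint saddles, whose depth decays at an arbitrarily small exponential rate. We then replace the boundary term by a steep sawtooth that is $C^0$ close to it. The homology created by the saddles survives this change. Apart from a negligible number, the new critical points correspond to chords between the fibres over the corners of the sawtooth.

Two ideas in this argument come from elsewhere. The comparison of entropy with the number of critical points that are stable under $C^0$ perturbation is the idea behind barcode entropy \cite{CGG1}, and thresholds that decay subexponentially were introduced in \cite{CGG2}. Functions with small variation and large differential are used by Ambrosioni, Biran and Cornea \cite{ABC} to approximate Lagrangians by iterated cones of cotangent fibres; see also Guillermou, Viterbo and Zhang \cite{GVZ}. We need none of the results of these papers, and no Floer theory.

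\section{\em Some properties of the counting functions}

For a linear map $L$ between Euclidean spaces, let $L^\wedge$ be the induced map of the full exterior algebras. Kozlovski \cite{Ko}, building on \cite{Y}, proved that a $C^\infty$ diffeomorphism $g$ of a closed manifold $Y$ satisfies
\begin{equation}
h_{top}(g)=\lim_{k\to\infty}\frac1k\log\int_Y\|(d_zg^k)^\wedge\|\,dz.\label{koz}
\end{equation}
From now on $D\subset T^*M$ is a closed disc bundle whose interior contains the support of the Hamiltonian generating $\Phi$. The next result is standard.

\begin{Proposition}\label{upper}
We have
\begin{gather*}
\limsup_{T\to\infty}\frac1T\log^+\int_{M\times M}n_T\le h_{top},\\
\limsup_{k\to\infty}\frac1k\log^+\int_{M\times M}N_k\le h_{top}(\Phi).
\end{gather*}
\end{Proposition}

\PROOF By the area formula, $\int N_k$ is the integral of the absolute Jacobian of $z\mapsto(\pi z,\pi\Phi^kz)$. This Jacobian vanishes outside $D$. On $D$ it is, up to a bounded factor, an $n\times n$ minor of $d_z\Phi^k$. Extend $\Phi$ by the identity to the fibrewise one point compactification of $T^*M$ and apply (\ref{koz}).

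Likewise $\int n_T$ is the integral over $\Sigma\times(0,T]$ of the absolute Jacobian of $(z,t)\mapsto(\pi z,\pi\phi_tz)$. Up to a bounded factor, this is the determinant of $d\pi\circ d_z\phi_t$ on the span of $T_z\Sigma_{\pi z}$ and the Reeb vector. It is therefore at most $C\|(d_z\phi_{\lfloor t\rfloor})^\wedge\|$, and (\ref{koz}) applies to $\phi_1$.
\QED

\begin{Proposition}\label{reduce}
For every fibrewise starshaped $\Sigma$ there is a compactly supported Hamiltonian diffeomorphism $\Phi$ of $T^*M$ such that $h_{top}(\Phi)\ge h_{top}$ and
\[N_k(x,y)\le 2\,n_k(x,y)\qquad\hbox{for all $k\geq1$ and all $x\ne y$.}\]
\end{Proposition}

\PROOF Take a smooth $g:\R\to[0,1]$ that vanishes outside $(1,3)$, increases strictly on $[1,2]$, decreases strictly on $[2,3]$ and has $g(2)=1$. The Hamiltonian $-\int_F^\infty g(s)\,ds$ is constant near the zero section, so it is smooth, and it has compact support. The flow of $F$ commutes with dilations of the fibres. Hence the time one map is
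\[\Phi(sz)=s\,\phi_{g(s)}(z),\qquad z\in\Sigma,\ s>0.\]
On $F^{-1}(2)$ it is conjugate to $\phi_1$, which gives the entropy bound. If $x\ne y$, a point $sz$ counted by $N_k(x,y)$ gives the chord $(z,kg(s))$, with $0<kg(s)\le k$. Each chord arises from at most two values of $s$.
\QED

\section{\em Simple examples}

Let $N$ be a closed surface of curvature $-1$ and let $M=N\times S^1$. Write covectors as $(\xi,p)$, with $\xi\in T^*N$ and $p\in\R$. Let $\nu$ be a norm on $\R^2$ whose unit ball is the rectangle $[-1,1]\times[-2,2]$ with its corners slightly and symmetrically smoothed. Then $\nu(a,b)=|a|$ for $|b|\le|a|$, and $\nu(a,b)=|b|/2$ near the axis $a=0$. Put $F=\nu(|\xi|,p)$ and $\Sigma=F^{-1}(1)$. The fibres of $\Sigma$ are convex, but not strictly convex.

The Reeb flow preserves $|\xi|$ and $p$. On each of their common level sets it is the product of a rotation of $S^1$ with the geodesic flow of $N$ run at speed $\partial_a\nu\in[0,1]$. The speed is $1$ when $p=0$. Thus $h_{top}=1$, and $\{p=0\}$ carries a measure of maximal entropy.

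On the invariant open set $U=\Sigma\cap\{|p|<1\}$ the $S^1$ coordinate is constant along orbits. So if $x$ and $y$ have different $S^1$ coordinates, no chord from $x$ to $y$ meets $U$. This lets us raise the entropy without changing the count.

\begin{Proposition}\label{timechange}
For every $A>1$ there is a Hamiltonian with regular level $\Sigma$ whose flow on $\Sigma$ has entropy at least $A$, while the average number of its chords of time at most $T$ grows at exponential rate at most $1$.
\end{Proposition}

\PROOF Choose a smooth $\alpha:\R\to[1,A]$ with $\alpha(0)=A$ and $\alpha(p)=1$ for $|p|\ge1/2$. Near $\Sigma$, let $H=1+\alpha(p)(F-1)$. On $\Sigma$ the Hamiltonian vector field of $H$ is $\alpha(p)$ times the Reeb field. Its entropy on $\{p=0\}$ is $A$. It agrees with the Reeb field outside $U$, so the two flows have the same counting function for almost every pair. Now apply Proposition \ref{upper} to the Reeb flow.
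\QED

The analogue of (\ref{manemap}) also fails for Lagrangian fibrations with compact fibres. Consider the torus $T^4$ with coordinates $(x_1,\xi_1,x_2,\xi_2)$, fibred over $(x_1,x_2)$. Take the product of a Hamiltonian diffeomorphism of the first $T^2$ of positive entropy with the identity of the second. This map preserves $x_2$, so almost no pair of fibres is joined by an orbit. A proof of (\ref{manemap}) must therefore use the global structure of $T^*M$.

\section{\em A generating function}

Fix $r_0>0$ such that $3r_0$ is less than the injectivity radius of $M$, and put $E(x,y)=\exp_x^{-1}y$ when $d(x,y)<3r_0$. The derivative $\partial_yE$ is invertible, and it and its inverse are uniformly bounded. Partial derivatives are taken in charts of $M$ and in the induced charts of $T^*M$.

\begin{Lemma}\label{step}
Let $\psi$ be a Hamiltonian diffeomorphism generated by a Hamiltonian supported in $D$. If $\psi$ is sufficiently $C^1$ close to the identity, there is a function $W$ on $T^*M$, supported in $D$ and with $|\partial_pW|<r_0$, such that
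\[A(x,p,y)=\langle p,E(x,y)\rangle-W(x,p)\]
has the following property. The map $(x,p,y)\mapsto(x,-\partial_xA)$ is a diffeomorphism from $\{\partial_pA=0\}$ onto $T^*M$, and on $\{\partial_pA=0\}$
\[\psi(x,-\partial_xA)=(y,\partial_yA).\]
Moreover $A$ is bounded on this set, and $\kappa:(x,-\partial_xA)\mapsto(x,p)$ is a diffeomorphism of $T^*M$ equal to the identity outside $D$.
\end{Lemma}

\PROOF We have $\psi^*\lambda-\lambda=da$ for a function $a$ supported in $D$. Given $z=(x,\xi)$, write $\psi(z)=(y,\eta)$; we may assume $d(x,y)<r_0$. Define $\kappa(z)=(x,p)$ by $\eta=p\circ\partial_yE(x,y)$. The map $\kappa$ is $C^1$ close to the identity and equals it outside $D$, so it is a diffeomorphism. Define $W$ by
\[W(\kappa(z))=\langle p,E(x,y)\rangle-a(z).\]
The triples $(x,p,y)$ obtained in this way form a manifold on which $(x,p)$ are coordinates and $A=a$. Differentiating along it gives
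\[\partial_xA\,dx+\partial_pA\,dp+\partial_yA\,dy=\eta\,dy-\xi\,dx.\]
Since $\partial_yA=\eta$ by the choice of $p$, we get $\partial_pA=0$ and $\partial_xA=-\xi$. The equation $\partial_pA=0$ says that $E(x,y)=\partial_pW(x,p)$. It determines $y$ from $(x,p)$, so it has no other solutions, and it shows that $|\partial_pW|<r_0$.
\QED

Cut a Hamiltonian isotopy ending at $\Phi$ into short pieces, so that $\Phi=\psi_{\ell-1}\circ\dots\circ\psi_0$ and Lemma \ref{step} applies to each $\psi_j$. Extend $\psi_j,W_j,A_j,\kappa_j$ to all $j\ge0$ with period $\ell$. Given $k\geq1$, let $K=k\ell$ and let $X$ be the set of sequences
\[(x_0,p_0,v_0,\dots,x_{K-1},p_{K-1},v_{K-1},x_K)\]
with $p_j\in T_{x_j}^*M$, $v_j\in T_{x_j}M$ and $x_{j+1}=\exp_{x_j}v_j$. It is a closed submanifold of $(T^*M\oplus TM)^K\times M$. For a smooth function $f$ on $M\times M$, define functions on $X$ by
\[S=\sum_{j=0}^{K-1}\big(\langle p_j,v_j\rangle-W_j(x_j,p_j)\big),\qquad S_f=S+f(x_0,x_K).\]
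On the open set $X^\circ$ where all $|v_j|<3r_0$, a point is determined by the $x_j$ and $p_j$, and $S=\sum A_j(x_j,p_j,x_{j+1})$.

For $z=(x,\xi)\in T^*M$ with $\Phi^k(z)=(y,\eta)$, put
\[\Psi(z)=(x,y),\qquad \Pi(z)=(\xi,-\eta)\in T^*_{(x,y)}(M\times M).\]
Thus $N_k(x,y)=\#\Psi^{-1}(x,y)$. Let $z_0=z$ and $z_{j+1}=\psi_j(z_j)$. We denote by $\zeta(z)$ the point of $X^\circ$ with $(x_j,p_j)=\kappa_j(z_j)$ and $x_K=y$. In what follows $C$ stands for various constants that do not depend on $k$.

\begin{Lemma}\label{morse}
(1) At $\zeta(z)$ we have $|S|\le Ck$, the derivative of $S$ in $(x_0,x_K)$ is $-\Pi(z)$, and the other partial derivatives vanish. The critical points of $S_f$ are the points $\zeta(z)$ for which
\begin{equation}
\Pi(z)=df(\Psi(z)).\label{crit}
\end{equation}

(2) Suppose that $a<b$ are regular values of $S_f$ and that the critical points with values in $(a,b)$ are nondegenerate. Then their number is at least
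\[\dim H_*(\{S_f\le b\},\{S_f\le a\};\Z_2).\]
\end{Lemma}

\PROOF The derivatives of $S_f$ in the $p_j$ vanish exactly when $v_j=\partial_pW_j$ for all $j$. Such a point lies in $X^\circ$, and by Lemma \ref{step} the map $\psi_j$ sends $(x_j,-\partial_xA_j)$ to $(x_{j+1},\partial_yA_j)$. For $0<j<K$ the derivative in $x_j$ is $\partial_yA_{j-1}+\partial_xA_j$. These derivatives vanish exactly when the pieces join up into an orbit. This proves (1).

For (2) it suffices, by \cite{Pal}, to verify the Palais--Smale condition for a complete metric. Give $T^*M\oplus TM$ the metric defined by the Levi-Civita connection, and give $X$ the induced metric, which is complete. Consider a sequence along which $|dS_f|\to0$. Varying $p_j$ in its fibre shows that $|v_j-\partial_pW_j|\to0$, so eventually all $|v_j|<2r_0$.

Now move one point $x_j$, $j\geq1$, with unit velocity $w$. Transport $p_j$ in parallel and keep the other $x_i$ and $p_i$ fixed. This is a tangent vector to $X$ of bounded length. The derivative of $S_f$ along it is
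\[\langle p_{j-1},\partial_yE(x_{j-1},x_j)\,w\rangle+O(1+|p_j|),\]
where we set $p_K=0$. Hence $|p_{j-1}|=O(1+|p_j|)$. By downward induction all the $p_j$ are bounded, and the sequence has a convergent subsequence.
\QED

We next compare the Hessian of $S_f$ with the linearized dynamics. Since $M$ is compact and connected, there is a finite family of charts with image $(-5,5)^n$, each extending to a slightly larger cube, such that any two points of $M$ lie in the inner cube $(-1,1)^n$ of one of them. For each $z$ choose one such chart for the pair $x_0,x_K$, and for every other $x_j$ a chart containing it in the inner cube. This gives coordinates on $X^\circ$ near $\zeta(z)$. We write vectors in these coordinates as
\[V=(X_0,P_0,\dots,X_{K-1},P_{K-1},X_K).\]
Let $|V|$ be the Euclidean norm and $|V|_\infty$ the largest of the norms of the blocks. Let $\mathcal H$ be the matrix of second derivatives of $S_f$ at $\zeta(z)$.

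\begin{Lemma}\label{hessian}
For every $V$ there are vectors $u_j=(X_j,\Xi_j)\in T_{z_j}T^*M$, $0\le j\le K$, such that for $j<K$
\[|u_{j+1}-d\psi_j\,u_j|\le C|\mathcal HV|_\infty,\qquad |P_j|\le C(|u_j|+|\mathcal HV|_\infty),\]
and
\[|(\Xi_0,-\Xi_K)-d^2f\cdot(X_0,X_K)|\le 2|\mathcal HV|_\infty.\]
The constant is uniform for $z$ in a compact set. In particular, a nondegenerate solution of (\ref{crit}) gives a nondegenerate critical point of $S_f$.
\end{Lemma}

\PROOF Let $b_j$, $\Xi_j$ and $\Xi'_{j+1}$ be the derivatives of $\partial_pA_j$, $-\partial_xA_j$ and $\partial_yA_j$ in the direction $(X_j,P_j,X_{j+1})$, and put $\Xi_K=\Xi_K'$. The blocks of $\mathcal HV$ are the $b_j$, the differences $\Xi_j'-\Xi_j$ for $0<j<K$, and the two components of $d^2f\cdot(X_0,X_K)-(\Xi_0,-\Xi_K)$. This gives the last inequality.

Suppose first that $b_j=0$. Since $\partial_y\partial_pA_j=\partial_yE$ is invertible, the vector $(X_j,P_j,X_{j+1})$ is tangent to $\{\partial_pA_j=0\}$. Lemma \ref{step} then gives
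\[(X_{j+1},\Xi_{j+1}')=d\psi_j\,u_j,\qquad (X_j,P_j)=d\kappa_j\,u_j.\]
In general, replacing $X_{j+1}$ by $X_{j+1}-(\partial_yE)^{-1}b_j$ makes $b_j$ vanish and changes $X_{j+1}$, $\Xi_j$ and $\Xi'_{j+1}$ by at most $C|b_j|$. So the two identities hold up to errors of size $C|b_j|$, and the first two inequalities follow.

If $\mathcal HV=0$, then $u_K=d\Phi^ku_0$ and $u_0$ solves the linearization of (\ref{crit}). At a nondegenerate solution this forces $u_0=0$, and then $V=0$.
\QED

\section{\em The main estimate}

We begin with a linking argument. Its hypotheses concern only the values of a function, which is why it will tolerate a $C^0$ perturbation.

\begin{Lemma}\label{link}
Let $G$ be a continuous function on a manifold $X$, and let $c\in\R$, $\rho>0$. Suppose $X$ contains $L$ disjoint boxes $B_i^-\times B_i^+$, each a product in some chart of two closed balls of complementary dimensions centred at $0$, such that
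\[\begin{array}{ll}
G\le c+\rho\ \hbox{ on }B_i^-\times0,\qquad & G\le c-2\rho\ \hbox{ on }\partial B_i^-\times0,\\[1mm]
G\ge c-\rho\ \hbox{ on }0\times B_i^+, & G\ge c+2\rho\ \hbox{ on }0\times\partial B_i^+.
\end{array}\]
If $c-2\rho<a<c-\rho$ and $c+\rho<b<c+2\rho$, then
\[\dim H_*(\{G\le b\},\{G\le a\};\Z_2)\ge L.\]
\end{Lemma}

\PROOF Let $Z=\bigcup_i0\times B_i^+$ and $Z'=\bigcup_i0\times\partial B_i^+$. The hypotheses give inclusions of pairs
\[\bigsqcup_i(B_i^-\times0,\partial B_i^-\times0)\longrightarrow(\{G\le b\},\{G\le a\})\longrightarrow(X\setminus Z',X\setminus Z).\]
By excision, the last pair has the homology of $\bigsqcup_i(B_i^-,B_i^-\setminus0)\times\operatorname{int}B_i^+$. So the composition is an isomorphism in homology, and it has rank $L$.
\QED

Assume now that $h=h_{top}(\Phi)>0$, and fix $\ep$ with $0<100n\ep<h$. Put
\[\Lambda=e^{\ep k}.\]
Everything below is for large $k$. Constants may depend on $\Phi$ and $\ep$.

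By the variational principle, there is an ergodic invariant probability measure $\mu$ on $D$ with $h_\mu>h-\ep$. At $\mu$-almost every point, split the tangent space into the sum of the Oseledets spaces with exponent $\le0$ and the sum of those with exponent $>0$. Let $P^-$ and $P^+$ be the corresponding projections; they commute with $d\Phi$. The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM} gives a finite measurable function $\beta$ with $\beta(\Phi^{\pm1}z)\le e^{\ep/3}\beta(z)$ and
\[\|d_z\Phi^{m}P^-\|\le\beta(z)e^{\ep m/3},\qquad\|d_z\Phi^{-m}P^+\|\le\beta(z)e^{\ep m/3}\qquad(m\ge0).\]
Zero exponents are allowed here. Choose a set $\Gamma\subset D$ with $\mu(\Gamma)>1/2$ on which $\beta$ is bounded and along whose orbits these estimates hold. For $z\in\Gamma$ write $T_{ji}=d_{\Phi^iz}\Phi^{j-i}$. Then, for large $k$,
\begin{equation}
\|T_{ji}P^-\|\le\Lambda\quad(0\le i\le j\le k),\qquad\|T_{ji}P^+\|\le\Lambda\quad(0\le j\le i\le k).\label{pesin}
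\end{equation}

\begin{Lemma}\label{gap}
For large $k$ and every $z\in\Gamma$ there is $s\in\{0,1,\dots,2n\}$ with the following property. If $d^2f=s\,\mathrm{Id}$ at $\Psi(z)$, then every eigenvalue of $\mathcal H$ has absolute value at least $\Lambda^{-3}$.
\end{Lemma}

\PROOF A Lagrangian subspace of $\R^{2n}\times\R^{2n}$ has the form $\{(A_1w,A_2w)\}$ with $A_1^tA_2$ symmetric. The polynomial $\det(A_2-sA_1)$ has degree at most $2n$. It does not vanish at $s=\sqrt{-1}$, because there $(A_2-sA_1)^*(A_2-sA_1)=A_1^tA_1+A_2^tA_2$. So it is nonzero at one of $0,1,\dots,2n$.

The vectors $((X_0,X_K),(\Xi_0,-\Xi_K))$ with $u_K=d_z\Phi^ku_0$ form a Lagrangian subspace. By compactness of the Lagrangian Grassmannian, we can choose $s\in\{0,\dots,2n\}$ so that
\begin{equation}
|u_0|+|u_K|\le C\,|(\Xi_0,-\Xi_K)-s(X_0,X_K)|\quad\hbox{whenever }u_K=d_z\Phi^ku_0,\label{trans}
\end{equation}
with $C$ depending only on $n$.

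Given $V$, let $\delta=|\mathcal HV|_\infty$ and take the $u_j$ of Lemma \ref{hessian}. The errors $e_i=u_{i\ell}-d\Phi\,u_{(i-1)\ell}$, $1\le i\le k$, satisfy $|e_i|\le C\delta$. Put
\[w_j=\sum_{1\le i\le j}T_{ji}P^-e_i-\sum_{j<i\le k}T_{ji}P^+e_i\qquad(0\le j\le k).\]
Then $w_j-d\Phi\,w_{j-1}=e_j$, and $|w_j|\le Ck\Lambda\delta$ by (\ref{pesin}). So $\bar u_j=u_{j\ell}-w_j$ is an orbit of $d\Phi$. The last inequality of Lemma \ref{hessian} and (\ref{trans}) give $|\bar u_0|+|\bar u_k|\le Ck\Lambda\delta$. Since
\[\bar u_j=T_{j0}P^-\bar u_0+T_{jk}P^+\bar u_k,\]
we get $|u_{j\ell}|\le Ck\Lambda^2\delta$ for all $j$. The first two inequalities of Lemma \ref{hessian} extend this bound to all the $u_j$ and $P_j$. Thus
\[|V|_\infty\le Ck\Lambda^2|\mathcal HV|_\infty\le\Lambda^3|\mathcal HV|_\infty.\]
It remains to take for $V$ an eigenvector.
\QED

\begin{Lemma}\label{saddles}
Let $\rho=\Lambda^{-11}/6$. For large $k$ there are a chart from our family, a number $c$ with $|c|\le Ck$, and polynomials $q_1,\dots,q_{2n}$ in one variable, of degree at most two and with coefficients bounded by $C$, with the following property. Let $Q(u)=\sum q_i(u_i)$ in the product chart on $M\times M$. If
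\[|f-Q|\le\rho/2\quad\hbox{on }[-3/2,3/2]^{2n},\]
then $G=S_f$ satisfies the hypotheses of Lemma \ref{link} with $L\ge e^{hk}\Lambda^{-48n-15}$.
\end{Lemma}

\PROOF Katok's entropy formula \cite[Theorem 1.1]{Ka} concerns the least number of $(k,\delta)$ Bowen balls needed to cover a set of $\mu$-measure at least $1/2$. It says that the lower exponential growth rate of this number tends to $h_\mu$ as $\delta\to0$. Hence there is $\delta>0$ such that, for all large $k$, the set $\Gamma$ contains a $(k,\delta)$-separated subset with at least $e^{hk}\Lambda^{-2}$ points.

Put $\theta=\Lambda^{-12}$. Sort these points $z$ according to:
\begin{itemize}
\item the chart chosen for the endpoints;
\item the number $s$ of Lemma \ref{gap};
\item the cube of a grid of mesh $\theta$ in $\R^{4n+1}$ that contains $(\Psi(z),\Pi(z),S(\zeta(z)))$.
\end{itemize}
There are at most $Ck\theta^{-4n-1}\le\Lambda^{48n+13}$ classes. So some class $\mathcal E$ has at least $e^{hk}\Lambda^{-48n-15}$ points. Fix $z^*\in\mathcal E$ and put
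\[c=S(\zeta(z^*)),\qquad Q(u)=\langle\Pi(z^*),u-\Psi(z^*)\rangle+\frac s2|u-\Psi(z^*)|^2.\]

Let $z\in\mathcal E$. By Lemma \ref{morse}(1), at $\zeta(z)$ we have $|S_Q-c|\le C\theta$ and $|dS_Q|\le C\theta$. The third derivatives of the $A_j$ are uniformly bounded near this point, and each variable occurs in at most two of the $A_j$. So the remainder in the second order Taylor expansion of $S_Q$ is at most $C|V|^3$, with $C$ independent of $k$. For $|V|\le\Lambda^{-4}$ this gives
\[\big|S_Q(\zeta(z)+V)-c-\tfrac12\langle\mathcal HV,V\rangle\big|\le C\Lambda^{-12}\le\rho/2,\]
where $\mathcal H$ is the Hessian of $S_Q$ at $\zeta(z)$. Therefore
\[\big|S_f(\zeta(z)+V)-c-\tfrac12\langle\mathcal HV,V\rangle\big|\le\rho.\]

Let $B^-$ and $B^+$ be the balls of radius $\Lambda^{-4}$ in the negative and positive spectral subspaces of $\mathcal H$. By Lemma \ref{gap} these subspaces are complementary, and on the boundaries of the balls $\frac12|\langle\mathcal HV,V\rangle|\ge\frac12\Lambda^{-11}=3\rho$. So the box $\zeta(z)+B^-\times B^+$ satisfies the four inequalities of Lemma \ref{link}.

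Finally, let $z\ne z'$ be points of $\mathcal E$. For some $i<k$ the points $\Phi^iz$ and $\Phi^iz'$ are at least $\delta$ apart. Applying $\kappa_0$, we see that the components $(x_{i\ell},p_{i\ell})$ of $\zeta(z)$ and $\zeta(z')$ are at least $\delta/C$ apart. Hence the boxes are disjoint for large $k$.
\QED

The next lemma turns these saddles into chords between fibres.

\begin{Lemma}\label{saw}
Let $\sigma=\Lambda^{-13}$ and $m=10/\sigma$, and let $L$ and the chart be those of Lemma \ref{saddles}. For large $k$ there is a set $\mathcal G\subset[-2,2]^{2n}$ with at most $m^{2n}$ points such that, for almost every $t\in[0,\sigma]^{2n}$,
\[L\le m^n+\sum_{g\in\mathcal G}N_k(g+t).\]
\end{Lemma}

\PROOF Put $R_i=k^2$ for $i\le n$ and $R_i=2k^2$ for $i>n$. Define
\[f_i(u)=\min\{q_i(v)+R_i|u-v|:\ v\in\sigma\Z\cap[-2,2]\}.\]
For large $k$, the slope $R_i$ exceeds the Lipschitz constant of $q_i$ on $[-5,5]$. So $f_i$ is piecewise linear with slopes $\pm R_i$, and it has at most $m$ corners, all in $[-2,2]$. Also
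\[|f_i-q_i|\le4k^2\sigma\ \hbox{ on }[-2,2],\qquad f_i\ge-C,\qquad f_i(u)\ge k^2-C\ \hbox{ for }|u|\ge3.\]
Let $\mathcal G$ be the product of the sets of corners of $f_1,\dots,f_{2n}$. By Sard's theorem, almost every $t\in[0,\sigma]^{2n}$ has the following two properties:
\begin{itemize}
\item every point of $\mathcal G+t$ is a regular value of $\Psi$;
\item for each $i\le n$, the functions $f_i(\cdot-t_i)$ and $f_{n+i}(\cdot-t_{n+i})$ have no common corner.
\end{itemize}
Fix such a $t$.

Take an even bump function of integral one that is positive exactly on $(-1,1)$. Rescale it to have support $[-\tau,\tau]$, where $0<\tau<\sigma$ will be taken very small, and let $\tilde f_i$ be its convolution with $f_i(\cdot-t_i)$. At distance at least $\tau$ from the translated corners, $|\tilde f_i'|=R_i$. Near a translated corner $v$,
\[\tilde f_i'(u)=\pm R_i\,\Theta\big((u-v)/\tau\big),\]
where $\Theta$ is a fixed odd function that maps $(-1,1)$ diffeomorphically onto itself.

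Let $\chi:M\times M\to[0,1]$ be a cutoff function supported in the product chart and equal to $1$ on $[-4,4]^{2n}$. Put
\[f=\chi\sum_i\tilde f_i(u_i)+(1-\chi)k^2.\]
On $[-3/2,3/2]^{2n}$ we have $|f-Q|\le Ck^2\sigma\le\rho/2$, so Lemma \ref{saddles} applies. Outside $(-4,4)^{2n}$ we have $f\ge k^2/2$. By Lemma \ref{morse}(1), a critical point of $S_f$ with endpoints there has value at least $k^2/2-Ck>c+2\rho$. The remaining critical points come from the solutions $z$ of
\begin{equation}
\Pi_i(z)=\tilde f_i'(\Psi_i(z)),\qquad i=1,\dots,2n,\label{system}
\end{equation}
with $\Psi(z)\in(-4,4)^{2n}$. We count them in two cases.

Suppose that $z=(x,\xi)\notin D$. Then $\Phi^k$ is the identity near $z$. Writing $x^i,\xi^i$ for the coordinates of $z$, the system becomes
\[\xi^i=\tilde f_i'(x^i),\qquad \tilde f_i'(x^i)+\tilde f_{n+i}'(x^i)=0,\qquad i=1,\dots,n.\]
Since $|\tilde f_i'|\le k^2<R_{n+i}$, the second equation has solutions only within $\tau$ of the corners of $f_{n+i}(\cdot-t_{n+i})$. For small $\tau$, the function $\tilde f_i'$ is constant near each of these corners, so each gives exactly one solution, and it is simple. Hence there are at most $m^n$ solutions outside $D$, all nondegenerate.

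Suppose that $z\in D$. Then $\Phi^kz\in D$, so $|\Pi(z)|\le C<k^2/2$. Thus (\ref{system}) forces every coordinate of $\Psi(z)$ to lie within $\tau$ of the corresponding coordinate of a point $g+t$, with $g\in\mathcal G$. There the system is equivalent to
\[\Psi_i(z)=g_i+t_i\pm\tau\,\Theta^{-1}\big(\Pi_i(z)/R_i\big),\qquad i=1,\dots,2n,\]
with signs determined by $g$. As $\tau\to0$, with $k$ and $t$ fixed, these equations converge in $C^1$ to $\Psi(z)=g+t$. The value $g+t$ is regular, and $\Psi$ is singular off the support of $\Phi$. So its preimage is a finite subset of the interior of the compact set $D$. By the implicit function theorem, for small $\tau$ there are exactly $N_k(g+t)$ solutions belonging to $g$, all nondegenerate.

By Lemma \ref{hessian}, the critical points of $S_f$ with value at most $c+2\rho$ are therefore nondegenerate, and their number is at most $m^n+\sum_gN_k(g+t)$. Choose regular values $a$ and $b$ in the intervals of Lemma \ref{link}. That lemma and Lemma \ref{morse}(2) show that the number is at least $L$.
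\QED

We can now answer Question I$'$.

\begin{Theorem}\label{maps}
Let $M$ be a closed connected manifold and $\Phi$ a compactly supported $C^\infty$ Hamiltonian diffeomorphism of $T^*M$. Then
\[\lim_{k\to\infty}\frac1k\log^+\int_{M\times M}N_k(x,y)\,dxdy=h_{top}(\Phi).\]
Moreover, if $0<\ep'<h_{top}(\Phi)$, then for all large $k$
\[\Vol\{(x,y):\ N_k(x,y)\ge e^{(h_{top}(\Phi)-\ep')k}\}\ge e^{-\ep'k}.\]
\end{Theorem}

\PROOF Apply the preceding lemmas with $\ep=\ep'/(100n)$. For large $k$ we have $2m^{2n}\le\Lambda^{26n+1}$. Since $h>100n\ep$, we also have $L\ge2m^n$. By Lemma \ref{saw}, for almost every $t\in[0,\sigma]^{2n}$ there is $g\in\mathcal G$ with
\[N_k(g+t)\ge\frac{L}{2m^{2n}}\ge e^{hk}\Lambda^{-74n-16}\ge e^{(h-\ep')k}.\]
Let $\Omega$ be the part of the product chart where $N_k\ge e^{(h-\ep')k}$. The translates $\Omega-g$, $g\in\mathcal G$, cover almost all of $[0,\sigma]^{2n}$. So the Lebesgue measure of $\Omega$ is at least $\sigma^{2n}/m^{2n}\ge\Lambda^{-52n-1}$, and its Riemannian volume is at least $\Lambda^{-100n}=e^{-\ep'k}$.

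This proves the second assertion. It implies $\int N_k\ge e^{(h-2\ep')k}$ for large $k$, and the first assertion follows from Proposition \ref{upper}. If $h_{top}(\Phi)=0$, that proposition alone suffices.
\QED

\begin{Theorem}\label{flows}
Let $M$ be a closed connected manifold and $\Sigma\subset T^*M$ a $C^\infty$ fibrewise starshaped hypersurface. Then its Reeb flow satisfies
\[\lim_{T\to\infty}\frac1T\log^+\int_{M\times M}n_T(x,y)\,dxdy=h_{top}.\]
Moreover, if $0<\ep<h_{top}$, then (\ref{large}) holds for all large $T$.
\end{Theorem}

\PROOF Take $\Phi$ from Proposition \ref{reduce} and $k=\lfloor T\rfloor$. Off the diagonal, $n_T\ge N_k/2$. Theorem \ref{maps} with $\ep'=\ep/2$ now gives (\ref{large}). Together with Proposition \ref{upper}, this gives the limit.
\QED

This answers Question I, and Proposition \ref{timechange} shows that the Reeb parametrization cannot be dropped from the statement. Estimate (\ref{large}) also shows that the mean can be replaced by any smaller power mean of positive order.

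\begin{Corollary}
For every fibrewise starshaped $\Sigma$ and every $r\in(0,1]$,
\[\lim_{T\to\infty}\frac1{rT}\log^+\int_{M\times M}n_T(x,y)^r\,dxdy=h_{top}.\]
\end{Corollary}

\PROOF The upper bound follows from H\"older's inequality and Proposition \ref{upper}. If $0<\ep<h_{top}$, then by (\ref{large}) the integral is at least $e^{r(h_{top}-\ep)T-\ep T}$ for large $T$.
\QED

We close with a consequence in Euclidean space. A compactly supported Hamiltonian diffeomorphism $\Phi$ of $\R^{2n}$ can be regarded as a map of the cotangent bundle of a large flat torus. Write $\Phi^k(x,\xi)=(x_k,\xi_k)$. Theorem \ref{maps} and the area formula give
\[h_{top}(\Phi)=\lim_{k\to\infty}\frac1k\log^+\int_{\R^{2n}}\Big|\det\frac{\partial x_k}{\partial\xi}\Big|\,dxd\xi.\]
Thus, for these maps, one fixed minor of $d\Phi^k$ can replace the whole exterior algebra in (\ref{koz}).

\end{document}
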